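\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\Morse}{\operatorname{Morse}}
\newcommand{\sMorse}{\operatorname{stMorse}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title[Sharp continuity and minimal intersections]
{Sharp continuity of Floer homology and minimal intersections of conormal bundles}
\author{Claude}
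\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast two non-compact Lagrangian submanifolds may approach
each other at infinity without destroying the continuity of Floer homology.
If their separation at distance $R$ is at least $\delta(R)$ and
$\int^\infty\delta=\infty$, Floer homology is invariant, whatever the growth
of the Hamiltonian. This fails for every decreasing $\delta$ with finite
integral. We then show that, over a closed manifold of dimension at least
eight, the least number of transverse intersections of the zero section with
a Hamiltonian image of a conormal bundle $\nu^*S$ is exactly the stable Morse
number of $S$. Hence the Morse number form of Arnold's conjecture is false in
cotangent bundles. The same construction disproves its degenerate form there.
\end{abstract}

\maketitle

\section{Introduction}

The Floer homology $HF(L,L')$ of two Lagrangian submanifolds of a symplectic
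manifold $(P,\omega)$, introduced in \cite{F}, is defined by counting the
solutions $u:\R\times[0,1]\to P$ of
\begin{equation}\label{floer}
\partial_\tau u+J_s\big(\partial_su-X_G(u)\big)=0,\qquad
u(\tau,0)\in L,\quad u(\tau,1)\in L'.
\end{equation}
If $L$ and $L'$ are non-compact, a Hamiltonian isotopy that moves their ends
can change this homology, most obviously by carrying an intersection point to
infinity. Oh \cite[Theorem I]{O2} showed that nothing else can go wrong,
provided that $P$ is Weinstein at infinity and that the Lagrangians and the
Hamiltonian are adapted to the Liouville flow there.

Oh's argument rests on the maximum principle, and he extended it to
asymptotically conical Lagrangians in \cite{O3}. Other authors have used the
monotonicity lemma \cite{Si2} instead: Nadler \cite{Na} for non-characteristic
isotopies in cotangent bundles, Ganatra, Pardon and Shende \cite{GPS} in
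Liouville sectors, and Nho \cite{Nh} for uniformly separated Lagrangians.
In these works the two Lagrangians stay a definite distance apart at infinity.
In Hamiltonian Floer theory, Groman \cite{Gr} found that bounds on the geometry
are needed only along a sequence of shells.

One would like compactness of the intersections to be the only hypothesis.
We show that it is not enough, and we find the exact rate of separation that
is needed. Let $\delta:[0,\infty)\to[0,1]$ be measurable. Roughly, an isotopy
$\LL=\{L_t\}$ is \emph{$\delta$-controlled} with respect to $L$ if, at distance
$R$ from a base point, $L\cup L_t$ looks like a single plane on balls of radius
$\delta(R)$ (Definition \ref{control}). In bounded geometry this only asks that
$L$ and $L_t$ be about $\delta(R)$ apart there.

\medskip
\noindent{\bf Theorem I.} {\it Let $L\subset P$ be a Lagrangian submanifold and
$\LL=\{L_t\}_{0\le t\le1}$ a Hamiltonian isotopy such that
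$\bigcup_tL\cap L_t$ is compact. Assume that $(L,L_0)$ is exact, or monotone
in the sense of condition {\rm(M)} of \S\ref{s:cont}.

$(1)$ If $(L,\LL)$ is $\delta$-controlled and $\int_0^\infty\delta=\infty$, then
$HF(L,L_t)$ is defined for every $t$, and there is a canonical isomorphism
$$h_\LL:HF(L,L_0)\to HF(L,L_1).$$

$(2)$ Let $\delta$ be positive and non-increasing, with
$\int_0^\infty\delta<\infty$. Then there is such a $\delta$-controlled pair in
$T^*S^1\times\C$, exact and of bounded geometry, with $L,L_0,L_1$ conical at
infinity, for which $HF(L,L_0)=0$ and $HF(L,L_1)\ne0$.}
\medskip

Part (1) assumes no convexity or tameness of $P$ and no bound on the
Hamiltonian. Conical Lagrangians are covered by $\delta\equiv1$.
A separation of order $1/R$ is allowed, and one of order $R^{-1-\e}$ is not.

Oh applied his theorem to the conormal bundles of transverse closed
submanifolds $S_1,S_2\subset M$. He bounded the number of transverse
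intersections of $\nu^*S_1$ with a deformation of $\nu^*S_2$ from below by
$\rank H_*(S_1\cap S_2)$ \cite[Theorem II]{O2}; see also \cite{EG}.
We ask for the optimal bound.

For a closed connected manifold $N$, let $\Crit(N)$ and $\Morse(N)$ be the least
numbers of critical points of a smooth function and of a Morse function. The
\emph{stable Morse number} $\sMorse(N)$ is the least number of critical points
of a Morse function $F$ on some $N\times\R^l$ such that $|d(F-Q)|$ is bounded
for a nondegenerate quadratic form $Q$ on $\R^l$. For disconnected $N$ we sum
over the components. Arnold's conjecture for the zero section $o_M\subset T^*M$
(see \cite{A}) predicts that $o_M$ meets each Hamiltonian image of itself in at
least $\Crit(M)$ points, and in at least $\Morse(M)$ points if the intersection
is transverse. Laudenbach and Sikorav \cite{LS,Si1} proved the lower bound
$\sMorse(M)$ in the transverse case, and Damian \cite{D} showed that this number
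can be smaller than $\Morse(M)$.

\medskip
\noindent{\bf Theorem II.} {\it Let $M$ be a closed manifold of dimension at
least $8$, and let $S_1,S_2\subset M$ be transverse closed submanifolds. There
is a compactly supported Hamiltonian diffeomorphism $\phi$ of $T^*M$ such that
$\nu^*S_1$ meets $\phi(\nu^*S_2)$ transversely in exactly $\sMorse(S_1\cap S_2)$
points. If $S_1=M$ this is optimal: for every closed submanifold $S$,
$$\min_\phi\,\#\big(o_M\cap\phi(\nu^*S)\big)=\sMorse(S),$$
where $\phi$ ranges over the Hamiltonian diffeomorphisms for which the
intersection is transverse.}

\medskip
\noindent{\bf Corollary.} {\it For every $m\ge8$ and every $c$, there are a
closed $m$-manifold $M$ and a Hamiltonian diffeomorphism $\phi$ of $T^*M$ such
that $\phi(o_M)$ meets $o_M$ transversely in at most $\Morse(M)-c$ points.}
\medskip

The degenerate form of the conjecture fails as well. Let $N^{16}$ be Iwase's
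$S^2$-bundle over $S^{14}$ \cite{I}, recalled in \S\ref{s:deg}.

\medskip
\noindent{\bf Theorem III.} {\it Let $M=N^{16}\times S^j$ with $j\ge23$. Then
$\Crit(M)\ge5$, but there is a Hamiltonian diffeomorphism $\phi$ of $T^*M$ such
that $o_M\cap\phi(o_M)$ consists of four points.}
\medskip

The strong forms of Arnold's fixed point conjecture were recently disproved
\cite{J,OA1,OA2,BK,JY}, and Gong \cite{Go} gave Lagrangian examples with
Clifford tori. All of these lie in closed symplectic manifolds containing
spheres of positive area. To our knowledge, the Corollary and Theorem III give
the first counterexamples for closed exact Lagrangians.

The closest work in method is \cite{OA1}, which inserts a stabilized Morse
function at the poles of a product of $2$-spheres. Dimitroglou Rizell and
Golovko \cite{DG} had earlier observed that the Morse number bound fails for the
non-compact Lagrangians $L\times\R^k$, $k\gg0$. Our point is that no extra factor
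is needed. The handles that obstruct cancellation lie near a complex of
dimension three, so $M$ itself has spare directions there. A change of
polarization turns these into stabilizing variables of any signature.

Theorem I is proved in \S\S\ref{s:est}--\ref{s:ex}. The remaining results are
proved in \S\S\ref{s:pol}--\ref{s:deg}, without Floer theory.

\section{Scale at infinity and $C^0$-estimates}\label{s:est}

In this section we prove the estimate that replaces the maximum principle.
Let $(P,\omega)$ be connected, and let $J$ be a compatible almost complex
structure whose metric is complete. Write $r$ for the distance from a base
point. Lagrangian submanifolds are properly embedded and have no boundary.
We write $L_t=\phi^t(L_0)$, where $\phi^t$ is the flow of any smooth Hamiltonian
$H$ for which this flow exists for $0\le t\le1$. We always assume that
$\bigcup_tL\cap L_t$ is compact.

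\begin{defn}\label{control}
A \emph{$C$-chart of radius $\rho$} at $x$ for a subset $Z\subset P$ is an
embedding $\psi$ into $P$ of the closed Euclidean ball $B(\rho)$ of dimension
$\dim P$ such that
$$\psi(0)=x,\qquad C^{-1}|v|\le|d\psi(v)|\le C|v|,$$
and $\psi^{-1}(Z)$ is empty or is the intersection of $B(\rho)$ with an affine
subspace. The pair $(L,\LL)$ is \emph{$\delta$-controlled} if there are $C\ge1$
and $R_0$ such that $L\cup L_t$ has a $C$-chart of radius $\delta(r(x))$ at $x$,
for all $t$ and all $x$ with $r(x)\ge R_0$ and $\delta(r(x))>0$.
\end{defn}

Multiplying $\delta$ by a constant only changes $C$.

\begin{exm}\label{bounded}
Say that $(L,\LL)$ has \emph{bounded geometry} if $L$ and each $L_t$,
separately, have $C$-charts of radius $1$ at every point, with one constant $C$.
Put $A_R=\{|r-R|\le1\}$ and
$$\delta(R)=\min\big\{1,\ \inf_t\operatorname{dist}(L\cap A_R,L_t\cap A_R)\big\}.$$
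A ball of radius $\delta(R)/4$ centered on $\{r=R\}$ meets at most one of $L$
and $L_t$, so the pair is $\delta$-controlled. If the Lagrangians and the metric
are conical at infinity, compactness of the intersections makes the Legendrian
ends disjoint, and $\delta(R)=1$ for large $R$.
\end{exm}

\begin{prop}\label{confine}
Suppose that $(L,\LL)$ is $\delta$-controlled and $\int^\infty\delta=\infty$.
Given $R_1\ge R_0$ and $E$, there is $R_2$ with the following property for all
$t$. Let $u:\R\times[0,1]\to P$ be smooth, with both ends converging to paths in
$\{r\le R_1\}$. Assume that on $u^{-1}\{R_1\le r\le R_2\}$ it is
$J$-holomorphic, has boundary on $L\cup L_t$, and has area at most $E$.
Then $u$ lies in $\{r<R_2\}$.
\end{prop}

\begin{proof}
We first recall the monotonicity lemma \cite{Si2} in the form we need. Let
$\psi$ be a $C$-chart of radius $\rho$, contained in $\{R_1<r<R_2\}$ and centered
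on the image of $u$. Let $a(\sigma)$ be the area of the part of $u$ in
$\psi(B(\sigma))$. It is positive for $\sigma>0$, since $u$ leaves the chart.
For almost every $\sigma$, the boundary of this part consists of curves in the
affine subspace, on which $\psi^*\omega$ vanishes, and of loops and arcs on
$\partial B(\sigma)$, of total length $\ell(\sigma)$. Close each arc by a segment
in the affine subspace and fill each loop by a cone. Stokes' theorem gives
$a\le C'\ell^2$, and the coarea formula gives $\ell\le C'\,da/d\sigma$, where
$C'$ depends only on $C$. Hence $a(\rho)\ge c\rho^2$ with $c=c(C)>0$.

Suppose that $u$ reaches $\{r=R_2\}$. Then it meets $\{r=R\}$ for every $R$ in
$I=[R_1+2C,R_2-2C]$. If $\delta(R)>0$, it therefore has area at least
$c\,\delta(R)^2$ in $r^{-1}(I_R)$, where
$I_R=[R-C\delta(R),R+C\delta(R)]$. By Vitali's lemma there are disjoint intervals
$I_{R^i}$ such that every $I_R$ meets some $I_{R^i}$ with
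$\delta(R)\le2\delta(R^i)$. In that case $|R-R^i|\le3C\delta(R^i)$. Thus
$$\int_I\delta\le12C\sum_i\delta(R^i)^2\le12CE/c,$$
which is false for large $R_2$.
\end{proof}

\section{Construction of the continuation isomorphism}\label{s:cont}

In this section we prove Theorem I\,(1). We use $\Z_2$-coefficients. Writing
$\mu$ for the Maslov index, we assume:

\smallskip
\noindent(M) There is $\kappa\ge0$ such that $\omega=\kappa\mu$ on all discs with
boundary on $L$ or $L_0$, and on all annuli with one boundary circle on each.
If $\kappa>0$, both minimal Maslov numbers are at least $3$.
\smallskip

\noindent Exact pairs satisfy (M) with $\kappa=0$.

A \emph{datum} is a pair $(G,\{J_s\})$ for \eqref{floer} such that $G$ and
$J_s-J$ have compact support. The generators are the chords of $X_G$ from $L$ to
$L'$. A datum is \emph{regular} if the chords are nondegenerate and the solutions
of index at most $2$ are transversely cut out. Regularity can be achieved by
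perturbations supported in any open set containing the generators \cite{FHS}.

Let $L'$ agree with some $L_t$ outside a compact set. Condition (M) bounds the
energy of solutions of given index and excludes bubbling in index at most $2$.
Proposition \ref{confine} confines these solutions, and those of the continuation
equations between data, to a compact set. The usual theory \cite{F,O1} therefore
applies and gives the following.

\smallskip
\noindent(F1) $HF(L,L')$ is defined and is canonically independent of the regular
datum. A compactly supported Hamiltonian isotopy $\{L'_t\}$ induces isomorphisms
$HF(L,L'_t)\to HF(L,L'_{t'})$ that are compatible with composition.

\smallskip
\noindent(F2) For such an isotopy, a datum that is regular at $t$ is regular at
all $t'$ near $t$. The isomorphism is then induced by the bijection that sends
each generator to the nearby one.
\smallskip

\noindent For (F2), recall that the continuation solutions of index $0$ converge,
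as $t'\to t$, to broken trajectories of total index $0$. These are constant, and
the implicit function theorem gives exactly one solution near each constant.

We never write down a continuation equation for $H$ itself. Instead we proceed
in short steps, as in the continuation of isolated invariant sets; compare
\cite{Pz,Na}.

\begin{thm}\label{system}
Under the hypotheses of Theorem {\rm I\,(1)}, there is a unique family of
isomorphisms $h_{t,t'}:HF(L,L_t)\to HF(L,L_{t'})$ that satisfies
$h_{t',t''}\circ h_{t,t'}=h_{t,t''}$ and the conclusion of {\rm(F2)}.
\end{thm}

We set $h_\LL=h_{0,1}$. By uniqueness it is compatible with concatenation, and it
is the usual map when $H$ has compact support.

\begin{proof}
Two such families agree for $t'$ near $t$, hence everywhere. The same holds on
any subinterval, so it suffices to construct the family near a given $t_0$.

Fix a constant $c$ and a compact set $K$ whose interior contains every
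$L\cap L_t$. Call a datum \emph{small} if $G$ and $J_s-J$ are supported in
$\operatorname{int}K$ and $\|G\|_{C^2}\le c$. Its chords lie in $K$. Every datum
is small for some $(K,c)$, and one regular datum for each $t$ suffices in the
uniqueness argument. So it is enough to verify (F2) for small data.

\emph{Step 1: a uniform energy bound.} By (M), the energy of a solution differs
from $\kappa$ times its index by a number that depends only on $t$, $G$ and the
two ends. This number is bounded uniformly over small data and $t\in[0,1]$.
Indeed, the chords form a $C^1$-precompact set of paths, along which the
linearized flows are uniformly bounded. For nearby ends and nearby $t$,
connecting strips are obtained from one another by adding thin collars, which
changes area and index by bounded amounts.

Hence one number $E$ bounds the energy of all solutions of index at most $2$. It
also bounds that of the continuation solutions of index at most $0$ between two
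small data, for homotopies supported in $K$ and close to the linear one in $G$.
Choose $R_1\ge R_0$ with $K\subset\{r<R_1\}$. Take $R_2$ from Proposition
\ref{confine}, and put $U=\{r\le R_2\}$.

\emph{Step 2: cutting off.} Let $\chi$ be a compactly supported function equal to
$1$ near $\bigcup_{t,t'}\phi^{t'}(\phi^t)^{-1}(U)$. Let $\varphi_t$ and
$\varphi'_t$ be the flows of $H$ and $\chi H$ from time $t_0$ to time $t$. Put
$$L'_t=\varphi'_t(L_{t_0}),\qquad \Psi_t=\varphi_t\circ(\varphi'_t)^{-1}.$$
Then $\Psi_t(L'_t)=L_t$, and the Hamiltonian generating $\Psi_t$ vanishes near
$U$. In particular $L'_t\cap U=L_t\cap U$. Also $L'_t=L_{t_0}$ outside
$\operatorname{supp}\chi$. By compactness of $\operatorname{supp}\chi$, there is
an interval $I$, open in $[0,1]$ and containing $t_0$, on which
$L\cap L'_t\subset\operatorname{int}K$.

\emph{Step 3: comparison.} For $t\in I$ and a small datum, the pairs $(L,L_t)$
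and $(L,L'_t)$ have the same generators. If $u$ is a strip between generators for
the second pair, then $\Psi_{t_0+s(t-t_0)}(u(\tau,s))$ is one for the first. It
has the same ends, index and symplectic area, because the Hamiltonian of $\Psi$
vanishes near the ends. So the bound $E$ holds for both pairs. Proposition
\ref{confine} uses the boundary condition only in $U$, and thus confines the
solutions of Step 1 to $U$ for both pairs.

The two pairs therefore have the same regular small data, the same complexes, and
the same continuation maps between small data. This identifies $HF(L,L_t)$ with
$HF(L,L'_t)$ for $t\in I$. Now apply (F1) and (F2) to the compactly supported
isotopy $\{L'_t\}$.
\end{proof}

\begin{rem}
We have $HF(\nu^*S_1,\nu^*S_2)\cong H_*(S_1\cap S_2;\Z_2)$ for transverse closed
submanifolds \cite{Pz,O2}. So Oh's lower bound, with $\Z_2$-coefficients, holds
for every isotopy of $\nu^*S_2$ that satisfies the hypotheses of Theorem I\,(1)
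for a conical metric.
\end{rem}

\section{Failure of continuity below the threshold}\label{s:ex}

In this section we prove Theorem I\,(2). The example is a quantitative version of
the known homotopy that reverses the gradient on an annulus without creating
critical points \cite[Chapter 4]{EM}. Kang \cite{Ka} describes a different
failure of invariance, which needs infinitely many generators.

For a function $f$ on a manifold $X$, write $\Gamma(f)\subset T^*X$ for the graph
of $df$. Take $X=S^1\times\R$ with coordinates $(\theta,s)$, and give
$P=T^*X=T^*S^1\times\C$ the flat metric, with base point on $o_X$ over $s=0$.
Let $L=o_X$. Let $f_1=s^2/2$, and let $f_0(s)$ satisfy $f_0'<0$ everywhere and
$f_0=-s|s|/2$ for $|s|\ge1$. Then $L$, $L_0=\Gamma(f_0)$ and $L_1=\Gamma(f_1)$ are
exact and conical at infinity. Since $L_0$ misses $L$, we have $HF(L,L_0)=0$.
Since $L_1$ meets $L$ cleanly in a circle, $HF(L,L_1)\cong H_*(S^1;\Z_2)$
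\cite{Pz}.

The two functions agree for $s\le-1$. We join them on the end $s\ge1$. By
smoothing $\delta$, choose $w(s)$ with $w''$ bounded, $w'$ non-increasing, and
$$\delta(s-1)\le w'(s)\le1,\qquad \lim_{s\to\infty}w(s)=0 .$$
The last condition is where $\int\delta<\infty$ is used.

Put $\vartheta=\alpha+A\sin\theta$. The mean of $\sin\vartheta$ over $S^1$ is
$J_0(A)\sin\alpha$, where $J_0$ is the Bessel function. Let $A_0$ be its first
positive zero. The mean then vanishes along the polygonal path
$$(\alpha,A):\quad(\pi,0)\to(\pi,A_0)\to(0,A_0)\to(0,0).$$
Along this path, let $v(\theta)$ be the primitive of $\sin\vartheta$ with mean
zero, and put $F=v(\theta)+w(s)\cos\vartheta$. This family runs from $-w$ to $w$,
and
$$dF=\big(\sin\vartheta+w\,\partial_\theta\cos\vartheta\big)\,d\theta
+w'\cos\vartheta\,ds .$$
For large $s$ we have $|w\,\partial_\theta\cos\vartheta|\le1/4$. One of
$|\sin\vartheta|$ and $|\cos\vartheta|$ is at least $1/2$, so $|dF|\ge w'/4$.
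The same bound holds along the linear paths from $-s^2/2$ to $-w$ and from $w$ to
$s^2/2$.

Concatenate the three families smoothly, and use a cut-off function to join the
result to $(1-t)f_0+tf_1$ on $s\le1$. This gives a path $f_t$ from $f_0$ to $f_1$
with uniformly bounded Hessians and with $|df_t|\ge w'(s)/4$ for large $s$.
Put $L_t=\Gamma(f_t)$. This is a Hamiltonian isotopy, by fiberwise translations,
and $\bigcup_tL\cap L_t$ is compact. The translation by $df_t$ is uniformly
bi-Lipschitz, so the geometry is bounded. For large $R$, a point of $L_t\cap A_R$
within distance $1$ of $L$ has $s$ large and $s\le R+1$. Its distance from $L$ is
therefore at least $w'(R+1)/4\ge\delta(R)/4$. By Example \ref{bounded}, the pair
is $\delta$-controlled. \qed

\section{Change of polarization}\label{s:pol}

In this section we show how spare directions of the base can serve as stabilizing
variables. For a vector bundle $F\to B$ we write $x$ for the base point and $y$
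for the fiber variable.

\begin{lem}\label{shear}
Let $Q_0,Q_1$ be fiberwise nondegenerate quadratic forms on $F$, of any
signatures. There is a symplectomorphism of $T^*F$ that fixes $o_F$ pointwise and
takes $\Gamma(b+Q_0)$ to $\Gamma(b+Q_1)$ for every function $b(x)$. There is also
one that fixes $o_F$ pointwise and takes $\nu^*B$ to $\Gamma(Q_1)$.
\end{lem}

\begin{proof}
In a local trivialization, let $(p,\xi)$ be dual to $(x,y)$. Since $\xi$ is the
restriction of a covector to the fiber, a field $A$ of symmetric forms on $F^*$
defines a global function $\frac12A(\xi,\xi)$ on $T^*F$. Its time-one map is
$$(x,y,p,\xi)\mapsto
\big(x,\ y+A\xi,\ p-\tfrac12\partial_xA(\xi,\xi),\ \xi\big).$$
It fixes $o_F$ pointwise and takes $Z(b,A')$ to $Z(b,A'+A)$, where
$$Z(b,A')=\big\{y=A'\xi,\ p=db-\tfrac12\partial_xA'(\xi,\xi)\big\}.$$
Finally $Z(0,0)=\nu^*B$, and $Z(b,G^{-1})=\Gamma\big(b+\frac12G(y,y)\big)$ for
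nondegenerate $G$.
\end{proof}

\begin{defn}
Let $B$ be a compact manifold with boundary, and let $B^+$ be $B$ with an open
outer collar attached. We call $B$ a \emph{plateau} of $f:X\to\R$ if $B^+$ is
embedded in $X$ with normal bundle $F$ and, in a tubular neighborhood,
$$f=\mathrm{const}+\lambda(x)+Q_0(y).$$
Here $Q_0$ is fiberwise nondegenerate, and $\lambda$ vanishes on $B$ and has
positive derivative along the collar lines outside $B$.

A \emph{stabilized function} on $(B,F)$ is a function $g=b(x)+Q(y)+h(x,y)$ on
$F|_B$. Here $b$ is constant on $\partial B$ with positive outward derivative,
$Q$ is \emph{any} fiberwise nondegenerate form, and $h$ has compact support over
the interior of $B$.
\end{defn}

A small sublevel set of $\lambda(x)+|y|^2$ on $B^+\times\R^a$ is $B\times D^a$
with its corners rounded. So if a regular sublevel set of a function is
diffeomorphic to $B\times D^a$, we may redefine the function inside it so that
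its only critical set there is the plateau $B$.

\begin{prop}\label{flip}
Let $B$ be a plateau of $f$ or of $-f$, and let $g$ be a stabilized function on
$(B,F)$. There is a Hamiltonian diffeomorphism of $T^*X$, supported in any given
neighborhood of $B$, that replaces the component $B$ of $o_X\cap\Gamma(f)$ by a
set in bijection with the critical points of $g$. Nondegenerate critical points
give transverse intersections.
\end{prop}

\begin{proof}
Reflection in the fibers of $T^*X$ reduces us to a plateau of $f$. Extend $b$ a
little into the collar, with positive derivative. Let $\chi$ be a cut-off function
equal to $1$ near $B$, with small support, and replace $f$ by $f+\e^2\chi b$. For
small $\e$, no critical point appears where $0<\chi<1$. None appears over the
collar where $\chi=1$, because $\lambda+\e^2b$ increases there. Over $B$ the
Lagrangian is now $\Gamma(\e^2b+Q_0)$, in a neighborhood whose size does not
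depend on $\e$.

Let $\Phi$ be the map of Lemma \ref{shear} that takes this graph to
$\Gamma(\e^2b+Q)$. Put $h_\e(x,y)=\e^2h(x,y/\e)$. Then
$$\e^2b+Q+h_\e=\e^2g(x,y/\e).$$
The isotopy $\Gamma(\e^2b+Q+th_\e)$ moves only points within distance $O(\e)$ of a
fixed compact subset of $\operatorname{int}B\subset T^*F$. After cutting off its
Hamiltonian, it is induced by a Hamiltonian isotopy supported in such a
neighborhood. Let $\psi$ be the time-one map. Since $\Phi$ fixes $o_F$ pointwise,
$\Phi^{-1}\psi\Phi$ is also supported within $O(\e)$ of that compact set. For small
$\e$ it therefore defines a Hamiltonian diffeomorphism of $T^*X$. The resulting
intersection points are the critical points of $\e^2g(x,y/\e)$.
\end{proof}

\begin{rem}\label{moves}
We will produce stabilized functions as follows. Let $b$ be a Morse function on
$B$ as in the definition. Attach an infinite collar to obtain $\widehat B$, extend
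$b$ by the collar coordinate, and consider $b-|y|^2$ on $F\to\widehat B$. Use the
gradient of a connection metric.

The region between two levels that enclose all critical values is a deformation
retract of $F$. The ascending and descending manifolds meet it in a compact set,
and away from them it is a product along the flow. It is thus a cobordism in which
all handle moves can be made with compact support. Since $\{b\le c\}\cong B$ for
large $c$, the outcome of such moves is a stabilized function on $(B,F)$.

All trajectories joining critical points of $b-|y|^2$ lie in $\widehat B$. So its
handle complex over $\Z[\pi_1B]$ is that of $b$, shifted up by $\rank F$ and
twisted by the automorphism $a\mapsto\pm a$, $a\in\pi_1B$, given by the orientation
character of $F$.
\end{rem}

\section{Minimal intersection of conormal bundles}\label{s:min}

In this section we prove Theorem II. Let $N$ be a closed connected $n$-manifold,
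with $n\ge1$, and put $\pi=\pi_1N$ and $\Lambda=\Z[\pi]$. Complexes are finite, free
and based over $\Lambda$, and their rank is the total number of basis elements. Let
$\DD$ be the complex of a handle decomposition of $N$ with one $0$-handle and one
$n$-handle. We prove a statement about arbitrary clean intersections.

\begin{thm}\label{realize}
Let $L,L'$ be Lagrangian submanifolds of dimension $m\ge8$ that intersect cleanly
along $N$. Let $\CC$ be a complex that is simple homotopy equivalent to $\DD$. Then
there is a Hamiltonian diffeomorphism $\phi$, supported in any given neighborhood
of $N$, such that $L$ meets $\phi(L')$ transversely in exactly $\rank\CC$ points.
\end{thm}

A \emph{trivial pair} in degrees $(i,i+1)$ is the complex
$\Lambda\xrightarrow{1}\Lambda$ in these degrees. A change of basis is
\emph{elementary} if it is a product of transvections, permutations, and
multiplications of basis elements by elements of $\pm\pi$. The next lemma follows
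the classical argument of Cockcroft and Swan \cite{CS}; we need to control the
degrees.

\begin{lem}\label{algebra}
Put $q=\max(n-1,5)$. After replacing $\CC$ by a simple homotopy equivalent complex
of the same rank, there are sums $\TT,\TT'$ of trivial pairs lying in degrees
$1,\dots,q$ such that $\DD\oplus\TT'$ becomes $\CC\oplus\TT$ after elementary
changes of basis in these degrees.
\end{lem}

\begin{proof}
Suppose that a basis element $e\in\CC_i$ is a boundary, $e=\partial z$. Add a trivial
pair $\partial u=v$ with $v$ in degree $i+1$, replace $v$ by $v+z$, and cancel $v+z$
against $e$. This trades $e$ for a generator of degree $i+2$. In this way we remove
all generators of negative degree. Since $H_0=\Z$, an integral change of basis then
makes all but one generator of degree $0$ a boundary, and we trade those too.

The dual operation lowers a degree by $2$. It removes all generators of degree
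greater than $\max(n,5)$. If $n\ge6$ it also removes all but one generator of degree
$n$, because $H^n(N;\Lambda)\cong\Z$. The two processes do not interfere.

Let $f:\DD\to\CC$ be a simple equivalence. It is an isomorphism on $H_0$ and $H^n$.
After changing signs of generators and applying a chain homotopy, we may therefore
assume that $f$ is the identity outside the degrees $1,\dots,q$.

Suppose that $f$ is an isomorphism in degrees below $i$, where $1\le i<q$. Since $f$
is an equivalence, $(f,\partial):\DD_i\oplus\CC_{i+1}\to\CC_i$ is onto. Choose a
section $(s,t)$, so that $fs+\partial t=1$. Add $\CC_i\xrightarrow{1}\CC_i$ to $\DD$
and $\DD_i\xrightarrow{1}\DD_i$ to $\CC$, both in degrees $(i,i+1)$. Redefine $f$ in
these two degrees by
$$f'_i(x,c)=(fx+\partial tc,\ x-sc),\qquad
f'_{i+1}(x,c)=(fx+tc,\ \partial x-sc).$$
This is a chain map. Composing it with the inclusion of $\DD$ and the projection to
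$\CC$ gives $f$, so it is a simple equivalence. Moreover
$$f'_i=\begin{pmatrix}1&f\\0&1\end{pmatrix}
\begin{pmatrix}0&1\\1&0\end{pmatrix}
\begin{pmatrix}1&-s\\0&1\end{pmatrix}$$
is elementary. By induction, $f$ becomes elementary in every degree except $q$. Then
$f_q$ is an isomorphism with zero Whitehead torsion. It becomes elementary after we
add trivial pairs in degrees $(q-1,q)$ to both sides.
\end{proof}

We also need a standard fact about thickenings; compare \cite{W}.

\begin{lem}\label{compress}
Let $U$ be a handlebody of dimension $d\ge7$ with one $0$-handle and no handle of
index greater than $3$. Then $U\cong B\times D^{d-6}$, where $B$ is a $6$-dimensional
handlebody with the same handle complex.
\end{lem}

\begin{proof}
We argue by induction on the handles. Consider an $i$-handle attached to
$B\times D^{d-6}$, with $1\le i\le3$. Since $2+3+(d-7)<d-1$, its attaching sphere can
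be moved off $(\text{cores of }B)\times S^{d-7}$. It is then homotopic to an embedded
sphere in $\partial B^5\times\{0\}$, and isotopic to it because $2\cdot2+2\le d-1$.
The normal bundle of this sphere in $\partial B$ is stably trivial and has rank
$6-i>i-1$, so it is trivial. Finally $\pi_{i-1}O(6-i)\to\pi_{i-1}O(d-i)$ is onto, so
the framing comes from one in $\partial B$.
\end{proof}

In a connected $d$-dimensional cobordism with handles ordered by index, the level
above the $i$-handles has the fundamental group of the cobordism when $2\le i\le d-3$.
The following moves are therefore available \cite{Ke,Mi}.
\begin{itemize}
\item[(H1)] A trivial pair can be added in degrees $(i,i+1)$ for $1\le i\le d-2$.
\item[(H2)] For $3\le i\le d-3$, every elementary change of basis in degree $i$ is
realized by handle slides.
\item[(H3)] For $3\le i\le d-4$, a trivial pair in degrees $(i,i+1)$ that is a based
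direct summand can be cancelled by the Whitney trick, leaving the complementary
summand.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{realize}]
\emph{Step 1: the local model.} Let $E$ be the normal bundle of $N$ in $L$, of rank
$k=m-n$. By \cite[\S3.4]{Pz}, the pair $(L,L')$ near $N$ is symplectomorphic to
$(o_E,\nu^*N)$ near $N$ in $T^*E$. The conformally symplectic maps
$(x,y,p,\xi)\mapsto(x,\e y,\e^2p,\e\xi)$ preserve both Lagrangians and shrink any
compact set towards $N$. So we may use any compactly supported Hamiltonian
diffeomorphism of $T^*E$. By Lemma \ref{shear}, we may replace $\nu^*N$ by
$\Gamma(|y|^2)$. We may then replace this by $\Gamma(f)$, for any $f$ on $E$ that
equals $|y|^2$ outside a compact set.

\emph{Step 2: the middle handles.} If $k\le1$, put $Y=N$. If $k\ge2$, let $Y$ be the
disc bundle of $E$. Then $d=\dim Y\ge7$, and $Y$ has a handle decomposition with
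complex $\DD$. In the second case $d=m$ and $q\le d-3$.

Take $\CC,\TT,\TT'$ from Lemma \ref{algebra}. Add $\TT'$ by (H1), and make the changes
of basis in degrees $3,\dots,d-3$ by (H2). Cancel all pairs of $\TT$ to which (H3)
applies. Up to elementary changes of basis in degrees $1,2,d-2,d-1$, the handle
complex is now $\CC\oplus\TT_0\oplus\TT_1$. Here $\TT_0$ consists of pairs in degrees
$(1,2)$ and $(2,3)$, and $\TT_1$ of pairs in degrees $(d-3,d-2)$ and $(d-2,d-1)$.
The summand $\TT_1$ and the changes in degrees $d-2,d-1$ occur only if $Y=N$.

Let $U_0$ be the union of the handles of index at most $3$. If $Y=N$, let $U_1$ be the
union of those of index at least $d-3$, turned upside down. No handle lies in both,
since $d\ge7$. By Lemma \ref{compress}, $U_i\cong B_i\times D^{d-6}$.

So $Y$ carries a function $f$ whose critical set consists of a plateau $B_0$ of $f$, a
plateau $B_1$ of $-f$ if $Y=N$, and one nondegenerate point for each remaining handle.
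These points correspond to the generators of $\CC$ in the remaining degrees. If $Y$ is
the disc bundle, add a constant to $f$ and extend it to $E$ as in Step 1 without new
critical points. If $Y=N$, use $|y|^2+\e\chi(y)f(x)$, with a cut-off function $\chi$
and small $\e$. In both cases the plateaus have normal bundles of rank $m-6$ in $E$.

\emph{Step 3: the extreme handles.} The complex of $B_0$ becomes $\CC_{\le3}\oplus\TT_0$
after elementary changes of basis in degrees $1$ and $2$, and $\pi_1B_0=\pi$. Apply
Remark \ref{moves} to $B_0$ and its normal bundle. This gives an $m$-dimensional
cobordism in which all degrees are raised by $m-6$. The twist by the orientation
character preserves trivial pairs and elementary changes of basis.

The changes of basis now lie in degrees $m-5$ and $m-4$. The pairs of $\TT_0$ lie in
degrees $(m-5,m-4)$ and $(m-4,m-3)$. Since $m-5\ge3$, both (H2) and (H3) apply. We
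obtain a stabilized Morse function with $\rank\CC_{\le3}$ critical points, and
Proposition \ref{flip} replaces $B_0$ by that many transverse intersection points.

If $Y=N$, the same argument for the dual complex replaces $B_1$ by
$\rank\CC_{\ge d-3}$ points. The total number of intersection points is $\rank\CC$.
\end{proof}

\begin{proof}[Proof of Theorem II]
The conormal bundles intersect cleanly along $S_1\cap S_2$. Zero-dimensional components
need no change. Let $N$ be any other component, and take a function on $N\times\R^l$
that realizes $\sMorse(N)$. Up to a shift of degree, its Morse complex over $\Lambda$ is
simple homotopy equivalent to $\DD$ \cite{EG,D}. Apply Theorem \ref{realize} to each
component.

The lower bound for $S_1=M$ is that of \cite{LS,Si1}. The Lagrangian $\phi^{-1}(o_M)$
has a generating function on $M\times\R^l$ that is quadratic at infinity. The critical
points of its restriction to $S\times\R^l$ correspond to $\phi^{-1}(o_M)\cap\nu^*S$, and
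they are nondegenerate when the intersection is transverse.
\end{proof}

\begin{proof}[Proof of the Corollary]
We use the groups of Damian's examples \cite{D}. Let $\pi=(A_5)^k$. Its augmentation
ideal $I$ is generated by two elements as a module \cite{CGK}; a direct proof is in
\cite{OA1}. On the other hand, $\pi$ needs at least $\log_{60}k$ generators, since it
has $k$ distinct homomorphisms to $A_5$.

Let $M_0$ be a closed $m$-manifold with fundamental group $\pi$, and let $M_t$ be its
connected sum with $t$ copies of $S^2\times S^{m-2}$. The integers $\Morse(M_t)-2t$ are
non-negative and non-increasing, hence constant for $t\ge t_0$. A minimal Morse function
on $M_{t_0}$ has one minimum. So it has $l\ge\log_{60}k$ critical points $x_1,\dots,x_l$
of index $1$, and their boundaries generate $I$. On $M=M_{t_0+l}$ we obtain a minimal
Morse function whose complex has $l$ further generators $w_i$ of degree $2$, with
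$\partial w_i=0$.

Add two trivial pairs in degrees $(1,2)$, with lower generators $v_1,v_2$. Add multiples
of the $x_i$ to $v_1,v_2$ so that $\partial v_1,\partial v_2$ generate $I$. Then add
multiples of $v_1,v_2$ to the $x_i$ so that $\partial x_i=0$. Since $H_1=0$, we have
$x_i=\partial z_i$, where $z_i$ involves no $w_j$. Replace $w_i$ by $w_i+z_i$ and cancel
it against $x_i$. The resulting complex has rank $\Morse(M)-2l+4$. Take $k$ large and
apply Theorem \ref{realize} with $L=L'=o_M$.
\end{proof}

\section{Degenerate intersections}\label{s:deg}

In this section we prove Theorem III. We use the following result of Iwase
\cite[Example 3.6]{I}. There is a smooth $S^2$-bundle $N$ over $S^{14}$ with
$\cat N=3$; that is, $N$ cannot be covered by three open sets contractible in $N$. It
has cells of dimensions $0,2,14,16$, and the $14$-cell is attached by
$$\alpha=\eta_2\circ\gamma:S^{13}\to S^2,\qquad
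\gamma=\alpha_1(3)\circ\alpha_2(6):S^{13}\to S^3,\qquad \Sigma^4\gamma=0 .$$
Here $\eta_2$ is the Hopf map, $\alpha_1(3)\in\pi_6(S^3)$ has order $3$, and
$\alpha_2(6)$ is a suspension. The obstruction to $\alpha_1(3)$ being a co-H-map is
additive and lies in $\pi_6(S^5)=\Z_2$, so it vanishes \cite{BH}. Hence $\gamma$ is a
co-H-map.

For a based space $Z$, put $R(Z)=(Z\times S^4)\cup(*\times D^5)\subset Z\times D^5$. The
next computation is of the kind that underlies Iwase's counterexamples to Ganea's
conjecture.

\begin{lem}\label{homotopy}
The map $\alpha\times1$ sends the class of the top cell in
$\pi_{18}(S^{13}\times D^5,R(S^{13}))$ to zero in $\pi_{18}(S^2\times D^5,R(S^2))$.
\end{lem}

\begin{proof}
It suffices to prove the same for $\gamma\times1$. The inclusion
$R(S^3)\to S^3\times D^5$ is onto on homotopy groups, so the boundary map of this pair is
injective. We must therefore show that $R(\gamma)\circ\beta=0$, where
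$\beta:S^{17}\to R(S^{13})$ attaches the top cell.

For $Z=S^3$ or $S^{13}$, consider the composite $R(Z)\to R(Z\vee Z)\to Z\vee\Sigma^4Z$.
The first map is induced by the comultiplication. The second projects one copy of $R(Z)$
to $Z$ and collapses the other to $Z\wedge S^4$. The composite is a homology equivalence
of simply connected complexes, hence a homotopy equivalence. It is natural for co-H-maps,
so $R(\gamma)$ corresponds to $\gamma\vee\Sigma^4\gamma$.

Now $\pi_{17}(S^{13}\vee S^{17})=\pi_{17}(S^{13})\oplus\pi_{17}(S^{17})$. The first
component of $\beta$ vanishes, because the projection to $S^{13}$ extends over the top
cell. Thus $R(\gamma)\circ\beta$ is a multiple of the class of $\Sigma^4\gamma$, which is
zero.
\end{proof}

Let $N'$ be $N$ minus an open disc. For $j\ge23$, form the boundary connected sum
$$B=(N'\times D^{j-5})\ \natural\ (S^j\times D^{11}).$$

\begin{prop}\label{two}
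There is a stabilized function on $(B,B\times\R^5)$ with at most two critical points.
\end{prop}

\begin{proof}
Take a Morse function $b$ on $\widehat B$ with critical points $x_0,x_2,x_{14},x_j$ of the
indicated indices, and levels $c_0,c_1$ such that
$$b(x_0)<c_0<b(x_2)<c_1<b(x_{14})<b(x_j).$$
Because $B$ is a boundary connected sum, we may assume that the descending manifold of
$x_j$ meets the sphere $\{b=c_0\}$ inside a closed disc that misses the descending
manifolds of $x_2$ and $x_{14}$. Let $X\subset\widehat B$ be the complement of the closure
of the flow lines through this disc. It is open and invariant, and it contains $x_2$ and
$x_{14}$ but not $x_j$. Write $X_i=X\cap\{b\le c_i\}$. Then $X_0$ is contractible,
$X_1\simeq S^2$, and the cell of $x_{14}$ is attached to $X_1$ by $\alpha$.

Put $g=b-|y|^2$ on $\widehat B\times\R^5$. Put $\Omega=X\times\R^5$ and
$\Omega_i=\Omega\cap\{g\le c_i\}$. Pushing $y$ outwards shows that $\Omega_i$ is a
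deformation retract of
$$(X_i\times\R^5)\cup\big(X\times(\R^5\setminus0)\big).$$
In this model the attaching sphere $S^{18}$ of $x_{14}$ is
$(S^{13}\times D^5)\cup(D^{14}\times S^4)$. The second piece lies in the model of
$\Omega_0$, and the first is mapped by $\alpha\times1$. By Lemma \ref{homotopy}, the
sphere is homotopic in $\Omega_1$ into $\Omega_0$.

Let $V=\Omega\cap\{g=c_1\}$, a manifold of dimension $15+j$. Let $\Sigma\subset V$ be the
belt sphere of $x_2$, which has index $7$ for $g$. Up to homotopy, $\Omega_1$ is $V$ with a
cell of dimension $9+j$ attached. The flow identifies $V\setminus\Sigma$ with the
complement of a sphere of codimension $9+j$ in the level $\Omega\cap\{g=c_0\}$, and this
level is a deformation retract of $\Omega_0$. So $V\to\Omega_1$ and
$V\setminus\Sigma\to\Omega_0$ are $(8+j)$-connected.

It follows that $S^{18}$ is homotopic in $V$ into $V\setminus\Sigma$. Since
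$2\cdot18+2\le15+j$, it is isotopic to a sphere disjoint from $\Sigma$. We realize the
isotopy by changing the gradient-like field in a compact subset of $\Omega$. Then no
trajectory joins any two of $x_2,x_{14},x_j$. A compactly supported change of $g$ moves
these three points to one level \cite[\S4]{Mi}.

The level $\{g=c_0\}$ is connected, because all critical points have index and coindex at
least $2$. The regular part of the new critical level is the complement in $\{g=c_0\}$ of
three spheres of codimension at least $11$, so it is connected too. Hence the three points
lie on a smooth embedded arc in their level. By Takens' fusing lemma \cite{T}, critical
points on such an arc can be replaced by at most one critical point, by changing the
function near the arc. Only this point and $x_0$ remain, and Remark \ref{moves} finishes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem III]
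Let $f$ be a function on $M=N\times S^j$ with a finite number $c$ of critical points.
Choose $z\in S^j$ such that $N\times\{z\}$ contains no global maximum of $f$. Then
$N\times\{z\}$ lies in a sublevel set with at most $c-1$ critical points. By
Lusternik--Schnirelmann theory, it is covered by $c-1$ open sets contractible in $M$.
Projecting to $N$ gives $c-1\ge4$. Hence $\Crit(M)\ge5$.

Now take disjoint discs $D_0,D_1\subset N$, and let $D_\pm$ be the hemispheres of $S^j$.
After rounding corners, $M$ is the union along their common boundary of
\begin{align*}
U_0&=\big((N\setminus\operatorname{int}D_1)\times D_-\big)\cup(D_0\times D_+),\\
U_1&=\big((N\setminus\operatorname{int}D_0)\times D_+\big)\cup(D_1\times D_-).
\end{align*}
Each is $N'\times D^j$ with a $j$-handle attached along $\{x\}\times S^{j-1}$, with the
product framing. Moving $x$ to $\partial N'$ shows that this sphere bounds a disc in the
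boundary, and that its framing is the one induced by the disc. Therefore
$$U_i\cong(N'\times D^j)\ \natural\ (S^j\times D^{16})\cong B\times D^5 .$$
So $M$ has a function $f$ whose critical set is a plateau $B$ of $f$ together with a
plateau $B$ of $-f$. The graph $\Gamma(f)$ is Hamiltonian isotopic to $o_M$. Propositions
\ref{flip} and \ref{two} replace each plateau by at most two intersection points.

The total is exactly four. Indeed, $M$ has a nonzero product of three cohomology classes of
positive degree, so at least four points are forced \cite{H,LS}.
\end{proof}

\section{Further questions}

Theorem II determines the minimum only when one of the submanifolds is $M$. For general
$S_1$ and $S_2$ we have proved that $\sMorse(S_1\cap S_2)$ is attained, but not that it is a
lower bound. We expect that it is not one in general. The reason is that the natural
coefficients of the Floer complex come from the fundamental group of the space of paths from
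$S_1$ to $S_2$, which may be much smaller than that of $S_1\cap S_2$.

The assumption $\dim M\ge8$ provides two directions normal to the $6$-manifolds of Lemma
\ref{compress}. We do not know whether Theorem II holds in lower dimensions.

Finally, the manifolds of Theorem III have $\cat M=3$ \cite{I}. They therefore leave open
whether $\cat M+1$ is always a lower bound for $\#(o_M\cap\phi(o_M))$.

\end{document}
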